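\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Ered}{\mathcal{E}_{\mathrm{red}}}
\newcommand{\Dirac}{\mathsf{D}}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
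\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Vol}{Vol}

\title[Yang--Mills minimizers which are not instantons]{Irreducible but non-self-dual Yang--Mills minimizers on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
On a compact homogeneous four-manifold, an $\SO(3)$-connection of least Yang--Mills energy is self-dual, anti-self-dual or reducible. We prove that this property characterizes the homogeneous ones among the simply connected K\"ahler--Einstein surfaces of non-negative scalar curvature. In particular, it fails for every Ricci-flat K3 surface. We also prove that it fails for an open dense set of metrics on every simply connected closed four-manifold with $b^+\geq 2$ or $b^-\geq 2$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background and motivation}

Let $(X,g)$ be a closed oriented Riemannian four-manifold, and let $A$ be a connection on an $\SO(3)$-bundle $V$ over $X$. The curvature splits into a self-dual and an anti-self-dual part, and we have
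$$ \|F_A\|^2=\|F_A^+\|^2+\|F_A^-\|^2\,,\qquad 4\pi^2p_1(V)=\|F_A^+\|^2-\|F_A^-\|^2\,. $$
Hence an \emph{instanton}, that is, a connection with $F_A^+=0$ or $F_A^-=0$, has the least energy among all connections on $V$. We call any smooth connection of least energy on its bundle a \emph{minimizer}.

It is an old question, going back to Bourguignon, Lawson and Simons \cite{BLS,BL}, to what extent the converse holds. Abelian connections have to be set aside, since a harmonic two-form need not be self-dual or anti-self-dual. What remains is the question whether there are minimizers with holonomy group $\SO(3)$ which are not instantons. We call them \emph{mixed minimizers}.

On homogeneous four-manifolds there are none \cite{BL,Stern}. In particular, the non-self-dual Yang--Mills connections on $S^4$ and $\CC\PP^2$ constructed in \cite{SSU,SS,Bor} are not minimizers. The proofs in \cite{BL,Stern} use Killing fields to produce variations of the connection. Stern also observed that special holonomy can take over a part of the role of the Killing fields, and obtained restrictions on minimizers over Calabi--Yau threefolds in this way.

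This leaves open whether special geometry can replace homogeneity in dimension four. The first cases to look at are the Ricci-flat K3 surfaces and the K\"ahler--Einstein del Pezzo surfaces. For area minimizing surfaces, the analogous question was studied by Micallef and Wolfson \cite{MW}. They found a hyperk\"ahler metric on a K3 surface and a homology class in which no area minimizer is a sum of holomorphic curves. In this paper we answer the Yang--Mills question for all Ricci-flat K3 surfaces, for all K\"ahler--Einstein del Pezzo surfaces, and for generic metrics on all simply connected four-manifolds outside of five intersection forms.

\subsection{Approach and main results}

We begin with the precise form of the result for homogeneous spaces.

\begin{theorem}[{\cite[Theorem 1.1]{Stern}}]\label{thm:stern}
Let $A$ be a minimizer on a principal bundle with compact structure group over a compact oriented homogeneous Riemannian four-manifold. Then the adjoint bundle has parallel subbundles $\mathfrak k^+$ and $\mathfrak k^-$ such that $F_A^\pm$ takes values in $\mathfrak k^\pm$ and $[\mathfrak k^+,\mathfrak k^-]=0$.
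\end{theorem}

For a mixed minimizer, both subbundles would be the whole adjoint bundle, which is not abelian. So the theorem indeed excludes mixed minimizers.

On a general manifold, a minimizing sequence can bubble, and its limit can lie on a different bundle \cite{Sedlacek}. Yin showed that this only happens in the presence of instantons.

\begin{theorem}[{\cite[Theorem 1.4]{Yin}}]\label{thm:yin}
Let $V$ be an $\SO(3)$-bundle over a closed oriented Riemannian four-manifold. If $V$ carries no minimizer, then there is an instanton on an $\SO(3)$-bundle $V'$ with $w_2(V')=w_2(V)$, where $p_1(V')\neq p_1(V)$ lies in the closed interval between $0$ and $p_1(V)$.
\end{theorem}

In order to get a mixed minimizer out of this, we have to rule out instantons and reducible minimizers for one and the same bundle. Our first main result is the following converse to Theorem~\ref{thm:stern}.

\begin{theorem}[Section~\ref{subsec:KE}]\label{thm:main-KE}
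Let $(X,g)$ be a simply connected compact K\"ahler--Einstein surface of non-negative scalar curvature. Then $(X,g)$ admits a mixed minimizer if and only if it is not homogeneous. More precisely:
\begin{enumerate}[label=(\roman*)]
\item A K3 surface with any K\"ahler metric admits a mixed minimizer on a bundle with $p_1=-2$ or $p_1=-4$.
\item A blowup of $\CC\PP^2$ in $n$ points, $3\leq n\leq 8$, with any K\"ahler--Einstein metric admits a mixed minimizer on the bundle with $w_2=w_2(X)$ and $p_1=5-n$.
\end{enumerate}
\end{theorem}

The second main result says that the existence of mixed minimizers is the typical behaviour. We write $b^\pm$ for the dimensions of the spaces of self-dual and anti-self-dual harmonic two-forms, and $\sigma=b^+-b^-$ for the signature.

\begin{theorem}[Theorem~\ref{thm:generic}, Corollary~\ref{cor:psc}, Corollary~\ref{cor:every}]\label{thm:main-general}
Let $X$ be a simply connected closed oriented smooth four-manifold.
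\begin{enumerate}[label=(\roman*)]
\item If $b^+\geq2$ or $b^-\geq 2$, then there is a $C^0$-open and $C^\infty$-dense set of metrics on $X$ all of which admit a mixed minimizer.
\item If $|\sigma|\geq 4$, then every metric of positive scalar curvature on $X$ admits a mixed minimizer.
\item If $\sigma\equiv4\pmod 8$, or if the intersection form is definite of rank at least $4$, then every metric on $X$ admits a mixed minimizer.
\end{enumerate}
\end{theorem}

In each case we find a bundle on which the infimum of the energy is attained and \emph{every} minimizer is mixed.

The closest earlier work is \cite{Yin}. In \cite[Remark 1.5]{Yin} it is pointed out that Theorem~\ref{thm:yin} yields minimizers for generic metrics when the expected dimension of the instanton moduli space is negative and the intersection form leaves no room for reducible connections. Part (iii) of Theorem~\ref{thm:main-general} and the non-spin case of part (i) follow this line of argument. It cannot work on a K3 surface, where every $\SO(3)$-bundle with $w_2\neq0$ carries a reducible Yang--Mills connection.

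For spin manifolds we therefore let the bundle depend on the metric. Among the non-zero integral classes of non-negative square, we take one whose self-dual part is shortest. We graft instantons onto the corresponding split connection, which strictly lowers the self-dual energy. Since the intersection form is even, a split connection on the new bundle with such a low self-dual energy would produce a class that is shorter still. For del Pezzo surfaces the difficulty is instead that the metric is not generic. There we exclude instantons by a non-abelian version of an estimate of Gursky and LeBrun \cite{GL}.

The intersection forms not covered by Theorem~\ref{thm:main-general}(i) are those of $S^4$, $\CC\PP^2$, $\overline{\CC\PP}{}^2$, $S^2\times S^2$ and $\CC\PP^2\#\overline{\CC\PP}{}^2$. The first four of these manifolds carry homogeneous metrics. Some hypothesis is needed in (i), since no metric on $S^4$ admits a mixed minimizer; see Remark~\ref{rem:w-zero}. We do not know whether the conclusion of (i) holds for all metrics.

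\subsection{Structure of the paper}

In Section~\ref{sec:existence} we give a short proof of the form of Yin's existence theorem that we need, together with the strict grafting inequality on which it rests.

In Section~\ref{sec:irreducibility} we find bundles on which no reducible connection is a minimizer.

In Section~\ref{sec:instantons} we rule out instantons for these bundles and deduce the main results.

Throughout the rest of the text, $X$ is a simply connected closed oriented smooth four-manifold and $g$ is a smooth Riemannian metric on it. Complex surfaces carry their complex orientation.

\section{Existence of minimizers}\label{sec:existence}

\subsection{Bundles and their energies}

We write $\Gamma\coloneqq\Ho^2(X,\ZZ)$. This is a unimodular lattice, and $\Ho^2(X,\ZZ/2)=\Gamma/2\Gamma$. By an $\SO(3)$-bundle we mean an oriented Euclidean vector bundle of rank $3$.

\begin{definition}
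A pair $(w,p)\in\Gamma/2\Gamma\times\ZZ$ is admissible if $p\equiv y^2\pmod 4$ for one, hence for every, lift $y\in\Gamma$ of $w$.
\end{definition}

By \cite{DW}, the map $V\mapsto(w_2(V),p_1(V))$ is a bijection from the isomorphism classes of $\SO(3)$-bundles to the admissible pairs. We denote the bundle belonging to $(w,p)$ by $V_{w,p}$. All pairs below are understood to be admissible.

We identify $\mathfrak{so}(V)$ with $V$, so that the Lie bracket becomes the cross product and the curvature becomes a $V$-valued two-form. For a smooth connection $A$ on $V_{w,p}$ we set
$$ e^\pm(A)\coloneqq\frac1{4\pi^2}\int_X|F_A^\pm|^2\,,\qquad e(A)\coloneqq e^+(A)+e^-(A)\,. $$
The Chern--Weil formula reads
\begin{equation}\label{eq:CW}
e^+(A)-e^-(A)=p\,.
\end{equation}
Taking infima over all smooth connections on $V_{w,p}$, we define
$$ m^\pm(w,p)\coloneqq\inf e^\pm\,,\qquad \cE(w,p)\coloneqq\inf e\,. $$
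By \eqref{eq:CW}, the three functionals have the same minimizing sequences, and
\begin{equation}\label{eq:infima}
\cE(w,p)=2m^+(w,p)-p=2m^-(w,p)+p\geq|p|\,.
\end{equation}
Reversing the orientation of $X$ exchanges $e^+$ with $e^-$ and $p$ with $-p$. It does not affect the notion of a mixed minimizer.

\begin{definition}
The pair $(w,p)$ lies in the gap if there is no anti-self-dual connection on any $V_{w,p'}$ with $p'\geq p$, and no self-dual connection on any $V_{w,p'}$ with $p'\leq p$.
\end{definition}

\begin{remark}\label{rem:gap}
Let $w\neq0$. As $X$ is simply connected, no $V_{w,p'}$ carries a flat connection. By \eqref{eq:CW}, an anti-self-dual connection thus requires $p'<0$, and a self-dual one requires $p'>0$. Hence, for $p\leq0$ we only have to exclude anti-self-dual connections with $p\leq p'<0$, and for $p\geq 0$ we only have to exclude self-dual connections with $0<p'\leq p$. In particular, $(w,0)$ always lies in the gap.
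\end{remark}

This section is devoted to the following statement.

\begin{theorem}[{compare \cite[Theorems 1.4 and 1.6]{Yin}}]\label{thm:existence}
Let $(w,p)$ and $(w,p')$ be admissible pairs.
\begin{enumerate}
\item If $p<p'$, then $m^+(w,p)\leq m^+(w,p')$. If $p>p'$, then $m^-(w,p)\leq m^-(w,p')$.
\item Let $A$ be a Yang--Mills connection on $V_{w,p'}$. If $p<p'$ and $F_A^+\neq0$, then $m^+(w,p)<e^+(A)$. If $p>p'$ and $F_A^-\neq0$, then $m^-(w,p)<e^-(A)$.
\item The pair $(w,p)$ lies in the gap if and only if $\cE(w,p)>|p|$. In this case $V_{w,p}$ carries a minimizer.
\end{enumerate}
\end{theorem}

We do not claim that this theorem is new. Since everything below depends on the strictness of the inequalities in (2), we include a proof.

\subsection{Grafting an instanton}

The idea that a suitably rotated small instanton lowers the energy through its interaction with the background curvature is due to Taubes \cite{Taubes}.

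\begin{lemma}\label{lem:graft}
Let $A$ be a smooth connection on $V_{w,p}$. For small $\lambda>0$ there are smooth connections $A_\lambda$ on $V_{w,p-4}$ with
$$ e^+(A_\lambda)=e^+(A)+O(\lambda^2)\,. $$
If $A$ is Yang--Mills and $F_A^+\neq0$, they can be chosen such that, for some $\kappa>0$,
$$ e^+(A_\lambda)=e^+(A)-\kappa\lambda^2+O(\lambda^{8/3})\,. $$
\end{lemma}

\begin{proof}
The proof has three steps. Constants $C$ do not depend on $\lambda$.

\textsc{Step 1.} We construct $A_\lambda$. Fix a point $o\in X$ and oriented normal coordinates $x^1,\dots,x^4$ on a small ball $B_{2\rho}$ around $o$, and put $r=|x|$. In a radial gauge we have $A=d+a$ with $|a|\leq Cr$. Let
$$ \omega_1=dx^{12}+dx^{34}\,,\quad\omega_2=dx^{13}+dx^{42}\,,\quad\omega_3=dx^{14}+dx^{23}\,, $$
and write $F_A^+(o)=\sum_i\omega_i\otimes v_i$ with $v_i\in\RR^3$. Let $\theta_i$ be the contraction of $r^{-2}\omega_i$ with the vector field $r\partial_r$. Then $d\theta_i=2\theta_j\wedge\theta_k$ for every cyclic permutation $(i,j,k)$ of $(1,2,3)$.

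For an oriented orthonormal basis $\xi_1,\xi_2,\xi_3$ of $\RR^3$ we consider the connection form
$$ I\coloneqq-2f\sum_i\theta_i\otimes\xi_i\,,\qquad f\coloneqq\frac{\lambda^2}{r^2+\lambda^2}\,. $$
Its curvature
$$ F_I=4f(1-f)\sum_{i}\Bigl(\frac{dr}r\wedge\theta_i-\theta_j\wedge\theta_k\Bigr)\otimes\xi_i $$
is anti-self-dual for the Euclidean metric. This is the standard instanton on $S^4$ with $p_1=-4$ and scale $\lambda$, written in a gauge which is regular at infinity. It extends smoothly over the origin after a gauge transformation on $\RR^4\setminus\{0\}$; see \cite[Section 3.4]{DK}. Since $g$ differs from the Euclidean metric by $O(r^2)$, we have with respect to $g$
\begin{equation}\label{eq:I-bounds}
|I|\leq\frac{C\lambda^2}{r(r^2+\lambda^2)}\,,\qquad |F_I^+|+|[a\wedge I]|\leq\frac{C\lambda^2}{r^2+\lambda^2}\,.
\end{equation}

Put $t\coloneqq\lambda^{2/3}$, and assume $t<\rho$. Let $\beta$ be a cutoff function with $\beta=0$ on $B_{t/2}$, $\beta=1$ outside $B_t$ and $|d\beta|\leq C/t$. Let $\gamma$ be a fixed cutoff function with compact support in $B_{2\rho}$ and $\gamma=1$ on $B_\rho$. We define $A_\lambda$ to be $A$ outside $B_{2\rho}$, and
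$$ A_\lambda\coloneqq d+\beta a+\gamma I\qquad\text{on }B_{2\rho}\setminus\{o\}\,. $$
Near $o$ this is the standard instanton. Hence $A_\lambda$ extends to a smooth connection on the connected sum of $V_{w,p}$ with the instanton bundle, which is $V_{w,p-4}$.

\textsc{Step 2.} We estimate the energy. On $B_t$ we have
$$ F_{A_\lambda}=F_{\beta a}+F_I+\beta[a\wedge I]\,, $$
so $|F^+_{A_\lambda}|\leq C$ by \eqref{eq:I-bounds}. Thus $B_t$ contributes $O(t^4)=O(\lambda^{8/3})$ to both $e^+(A_\lambda)$ and $e^+(A)$.

On $\Omega\coloneqq X\setminus B_t$ we have $A_\lambda=A+c$ with $c=\gamma I$. Hence $F_{A_\lambda}^+=F_A^++G$, where
$$ G=\bigl(d_Ac+\tfrac12[c\wedge c]\bigr)^+\,. $$
For $t\leq r\leq\rho$ we have $G=(F_I+[a\wedge I])^+$, and for $r\geq\rho$ the $C^1$-norm of $c$ is $O(\lambda^2)$. So \eqref{eq:I-bounds} gives $|G|\leq C\lambda^2r^{-2}$ and $|c|\leq C\lambda^2r^{-3}$, and therefore
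$$ \int_\Omega|G|^2=O(\lambda^4|\log\lambda|)\,,\qquad\int_\Omega|c|^2=O(\lambda^4t^{-2})=O(\lambda^{8/3})\,,\qquad\int_\Omega|c|=O(\lambda^2)\,. $$
Together with Stokes' theorem we obtain
\begin{equation}\label{eq:stokes}
\begin{split}
2\pi^2\bigl(e^+(A_\lambda)-e^+(A)\bigr)&=\int_\Omega\langle F_A^+\wedge d_Ac\rangle+O(\lambda^{8/3})\\
&=-\int_{\partial B_t}\langle F_A^+\wedge I\rangle-\int_\Omega\langle d_AF_A^+\wedge c\rangle+O(\lambda^{8/3})\,.
\end{split}
\end{equation}

\textsc{Step 3.} We compute the boundary term. From $d(r^2\theta_j)=2\omega_j$ we get
$$ \int_{\partial B_t}\omega_i\wedge\theta_j=\frac2{t^2}\int_{B_t}\omega_i\wedge\omega_j=2\pi^2t^2\delta_{ij}\,. $$
On $\partial B_t$ we have $F_A^+=\sum_i\omega_i\otimes v_i+O(t)$ and $ft^2=\lambda^2+O(\lambda^4t^{-2})$. It follows that
\begin{equation}\label{eq:boundary}
-\int_{\partial B_t}\langle F_A^+\wedge I\rangle=4\pi^2\lambda^2\sum_i\langle v_i,\xi_i\rangle+O(\lambda^{8/3})\,.
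\end{equation}
The last integral in \eqref{eq:stokes} is $O(\lambda^2)$, which proves the first assertion.

If $A$ is Yang--Mills, then $d_AF_A^+=0$ and this integral vanishes. If moreover $F_A^+\neq0$, we choose $o$ with $F_A^+(o)\neq0$. We view $\sum_i\langle v_i,\xi_i\rangle$ as a function of $(\xi_1,\xi_2,\xi_3)\in\SO(3)$. It has mean value zero. It does not vanish identically, since $\SO(3)$ spans the space of real $3\times3$ matrices. So we can choose the basis such that the sum is negative, and the second assertion follows from \eqref{eq:stokes} and \eqref{eq:boundary}.
\end{proof}

\subsection{Limits of minimizing sequences}

The only compactness result needed for Theorem~\ref{thm:existence} is the following one.

\begin{theorem}[{Sedlacek \cite{Sedlacek}; see also \cite{HTY}}]\label{thm:sedlacek}
Every minimizing sequence of connections on $V_{w,p}$ has a subsequence $(A_i)$ with the following property. There are a smooth Yang--Mills connection $A_\infty$ on some bundle $V_{w,p'}$, a finite set $S\subset X$ and a countable cover of $X\setminus S$ by balls, such that on each ball $A_i$ converges to $A_\infty$ weakly in $W^{1,2}$ with respect to suitable trivializations.
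\end{theorem}

In this situation $F_{A_i}^\pm$ converges to $F_{A_\infty}^\pm$ weakly in $L^2$ on each ball. We apply weak lower semicontinuity of the norm on the pieces of a measurable partition subordinate to the cover, and get
\begin{equation}\label{eq:lsc}
e^+(A_\infty)\leq m^+(w,p)\qquad\text{and}\qquad e^-(A_\infty)\leq m^-(w,p)\,.
\end{equation}

\begin{proof}[Finishing the proof of Theorem~\ref{thm:existence}]
The statements on $m^+$ in (1) and (2) follow from Lemma~\ref{lem:graft}. For (1) we apply its first assertion repeatedly. For (2) we apply its second assertion once and then use (1). The statements on $m^-$ follow by reversing the orientation.

If $(w,p)$ does not lie in the gap, then $m^+(w,p)=0$ or $m^-(w,p)=0$ by (1). Hence $\cE(w,p)=|p|$ by \eqref{eq:infima}.

Now let $(w,p)$ lie in the gap, and let $A_\infty$ on $V_{w,p'}$ be as in Theorem~\ref{thm:sedlacek}. If $p'>p$, then $F_{A_\infty}^+\neq0$ by the definition of the gap. So (2) gives $m^+(w,p)<e^+(A_\infty)$, contradicting \eqref{eq:lsc}. In the same way $p'<p$ is impossible. Thus $p'=p$, and $A_\infty$ is a minimizer by \eqref{eq:lsc}. It is not an instanton, again by the definition of the gap, so $\cE(w,p)=e(A_\infty)>|p|$.
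\end{proof}

\begin{remark}\label{rem:w-zero}
Because of the trivial connection, no pair $(0,p)$ lies in the gap. Hence every minimizer on a bundle with $w_2=0$ is an instanton. This applies to all bundles on $S^4$, and it explains why we work with $\SO(3)$ rather than $\SU(2)$.
\end{remark}

\section{Irreducibility of minimizers}\label{sec:irreducibility}

\subsection{Preliminaries on reducible connections}

For $y\in\Gamma$ we denote by $y^\pm$ the self-dual and anti-self-dual parts of its harmonic representative, and by $\|y^\pm\|$ their $L^2$-norms. Then
$$ y^2=\|y^+\|^2-\|y^-\|^2\,. $$

As $X$ is simply connected, the holonomy group of a connection is a connected Lie subgroup of $\SO(3)$. So either it is $\SO(3)$, in which case we call the connection \emph{irreducible}, or there is a parallel unit section, in which case we call it \emph{reducible}.

\begin{lemma}\label{lem:reducible}
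If $A$ is a reducible connection on $V_{w,p}$, then there is a lift $y\in\Gamma$ of $w$ with $y^2=p$ and $e^+(A)\geq\|y^+\|^2$. Conversely, for every lift $y$ of $w$ there is a Yang--Mills connection $A_y$ on $V_{w,y^2}$ with $e^+(A_y)=\|y^+\|^2$.
\end{lemma}

\begin{proof}
A parallel unit section $\nu$ gives a splitting $V_{w,p}=\RR\nu\oplus L$, where $L$ is a Hermitian line bundle with a connection. The class $y=c_1(L)$ is a lift of $w$ with $y^2=p$. Up to sign, we have $F_A=2\pi\varphi\otimes\nu$ for a closed form $\varphi$ representing $y$. The harmonic part of $\varphi^+$ is $y^+$, so $e^+(A)=\|\varphi^+\|^2\geq\|y^+\|^2$. For the converse we equip the line bundle with first Chern class $y$ with a connection whose curvature is harmonic.
\end{proof}

We write $\Ered(w,p)$ for the infimum of $e$ over the reducible connections on $V_{w,p}$, with the value $\infty$ if there are none.

\begin{definition}
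The pair $(w,p)$ is good for the metric $g$ if
$$ |p|<\cE(w,p)<\Ered(w,p)\,. $$
\end{definition}

\begin{lemma}\label{lem:good}
If $(w,p)$ is good for $g$, then $V_{w,p}$ carries a minimizer, and all minimizers on it are mixed. The set of metrics for which $(w,p)$ is good is open in the $C^0$-topology.
\end{lemma}

\begin{proof}
A minimizer exists by Theorem~\ref{thm:existence}(3). The first inequality shows that no minimizer is an instanton, and the second one shows that no minimizer is reducible.

If $(1+\eps)^{-1}g\leq g'\leq(1+\eps)g$, then the energies of any connection with respect to $g$ and $g'$ differ by a factor of at most $(1+\eps)^4$. The same then holds for $\cE(w,p)$ and $\Ered(w,p)$, which gives the openness.
\end{proof}

In this section we deal with the inequality $\cE<\Ered$. Recall that $\Gamma$ is even if and only if $X$ is spin, that is, if and only if $w_X\coloneqq w_2(X)$ vanishes.

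\subsection{Odd intersection forms}

Here a well-known congruence suffices.

\begin{lemma}\label{lem:odd}
If $p\equiv\sigma+4\pmod8$, then $(w_X,p)$ is admissible and $V_{w_X,p}$ carries no reducible connection.
\end{lemma}

\begin{proof}
The lifts $y$ of $w_X$ are the characteristic vectors of $\Gamma$. They satisfy $y^2\equiv\sigma\pmod8$; see \cite[Chapter II, \S5]{MH}. Hence $p\equiv y^2\pmod 4$ but $p\neq y^2$, and we conclude by Lemma~\ref{lem:reducible}.
\end{proof}

\begin{corollary}\label{cor:every}
If $\sigma\equiv4\pmod8$, or if $\Gamma$ is definite of rank at least $4$, then there is a class $w$ such that $(w,0)$ is good for every metric.
\end{corollary}

\begin{proof}
By Remark~\ref{rem:gap} and Theorem~\ref{thm:existence}(3), it suffices to find $w\neq0$ such that $(w,0)$ is admissible and $V_{w,0}$ carries no reducible connection.

In the first case $0$ is not a characteristic vector, so $w_X\neq0$, and we apply Lemma~\ref{lem:odd}. In the second case $\Gamma$ has an orthogonal basis by \cite{Donaldson}. We take for $w$ the class of the sum of four distinct basis vectors. This sum has square $\pm4$, and no lift of $w$ has square $0$.
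\end{proof}

\subsection{Even intersection forms}

For even lattices there is in general no topological obstruction to reducible connections.

\begin{remark}
In the K3 lattice, any two primitive vectors of the same square are related by an isometry. Hence every primitive vector $y$ has the form $f+\frac{y^2}{2}f'$ with $f^2=f'^2=0$ and $f\cdot f'=1$, and then $(y+2kf')^2=y^2+4k$. So every $V_{w,p}$ with $w\neq0$ on a K3 surface carries a reducible Yang--Mills connection.
\end{remark}

For the rest of this section we assume that $\Gamma$ is even and $b^+>0$. We consider the non-empty set
$$ \cC\coloneqq\{y\in\Gamma\mid y\neq0\,,\ y^2\geq0\}\,. $$
For $y\in\cC$ we have $\|y^+\|^2+\|y^-\|^2\leq2\|y^+\|^2$. Hence $y^+\neq0$, and only finitely many elements of $\cC$ satisfy a given bound on $\|y^+\|$. We can thus fix $x\in\cC$ with
\begin{equation}\label{eq:shortest}
0<\|x^+\|=\min_{y\in\cC}\|y^+\|\,.
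\end{equation}
We have $x\notin2\Gamma$, since otherwise $x/2\in\cC$ would be shorter.

\begin{lemma}\label{lem:shortest}
Let $y\in\Gamma$ satisfy $y\equiv x\pmod{2\Gamma}$ and $-4\leq y^2<0$. Then $\|y^+\|\geq\|x^+\|$.
\end{lemma}

\begin{proof}
The vectors
$$ u\coloneqq\frac{x+y}2\qquad\text{and}\qquad v\coloneqq\frac{x-y}2 $$
lie in $\Gamma$. They are non-zero, because $y^2<0\leq x^2$. We have
$$ u^2+v^2=\frac{x^2+y^2}2\geq-2\,. $$
As $u^2$ and $v^2$ are even integers, they cannot both be negative. So $u$ or $v$ lies in $\cC$, and \eqref{eq:shortest} gives
$$ \|x^+\|^2\leq\|u^+\|^2+\|v^+\|^2=\frac{\|x^+\|^2+\|y^+\|^2}2\,. $$
The assertion follows.
\end{proof}

We can now combine this with the strict grafting inequality.

\begin{theorem}\label{thm:spin}
Let $X$ be spin with $b^+>0$. For every metric $g$ there is an admissible pair $(w,p)$ with $w\neq0$ and $p\in\{-2,-4\}$ such that
$$ \cE(w,p)<\Ered(w,p)\,. $$
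Either $(w,p)$ is good, or $V_{w,p}$ carries an irreducible anti-self-dual connection.
\end{theorem}

\begin{proof}
Let $x$ be as in \eqref{eq:shortest} and let $w\neq0$ be its class in $\Gamma/2\Gamma$. As $x^2$ is even, there is a unique $p\in\{-2,-4\}$ with $p\equiv x^2\pmod4$.

The connection $A_x$ of Lemma~\ref{lem:reducible} is a Yang--Mills connection on $V_{w,x^2}$ with $e^+(A_x)=\|x^+\|^2>0$. Since $p<x^2$, Theorem~\ref{thm:existence}(2) gives
$$ m^+(w,p)<\|x^+\|^2\,. $$
On the other hand, Lemma~\ref{lem:reducible} and Lemma~\ref{lem:shortest} show that every reducible connection $A$ on $V_{w,p}$ satisfies
\begin{equation}\label{eq:red-bound}
e^+(A)\geq\|x^+\|^2>0\,.
\end{equation}
As $e=2e^+-p$, we obtain $\cE(w,p)<\Ered(w,p)$.

Suppose that $(w,p)$ is not good. Then it does not lie in the gap, by Theorem~\ref{thm:existence}(3). By Remark~\ref{rem:gap} there is an anti-self-dual connection on some $V_{w,p'}$ with $p\leq p'<0$. From $p'\equiv p\pmod4$ and $p\geq-4$ we get $p'=p$. This connection is irreducible by \eqref{eq:red-bound}.
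\end{proof}

\section{Exclusion of instantons}\label{sec:instantons}

It remains to show that the pairs found in Section~\ref{sec:irreducibility} lie in the gap. We do this for K\"ahler metrics on K3 surfaces, for metrics of positive scalar curvature, and for generic metrics.

\subsection{K3 surfaces}

\begin{proposition}\label{prop:K3}
For every K\"ahler metric on a K3 surface $X$ there is a good pair $(w,p)$ with $p\in\{-2,-4\}$.
\end{proposition}

\begin{proof}
A K3 surface is spin with $b^+=3$. By Theorem~\ref{thm:spin} it suffices to show that every anti-self-dual connection $A$ on a bundle $V$ with $p_1(V)\geq-4$ is reducible.

The curvature of $A$ is of type $(1,1)$ and orthogonal to the K\"ahler form. Hence $A$ makes $V_\CC\coloneqq V\otimes\CC$ a holomorphic bundle, and all holomorphic sections of $V_\CC$ are parallel by the Bochner formula; see \cite[Chapter 6]{DK}. Since $\ch(V_\CC)=3+p_1(V)$, the Riemann--Roch theorem gives
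$$ \chi(V_\CC)=3\chi(\cO_X)+p_1(V)=6+p_1(V)>0\,. $$
The canonical bundle is trivial and $V_\CC\cong V_\CC^\vee$, so $h^2(V_\CC)=h^0(V_\CC)$ by Serre duality. It follows that $h^0(V_\CC)>0$. The real or the imaginary part of a non-zero holomorphic section is a non-zero parallel section of $V$.
\end{proof}

\subsection{Metrics of positive scalar curvature}

Let $s$ be the scalar curvature of $g$, and let
$$ Y(g)\coloneqq\inf_{0\neq u\in W^{1,2}(X)}\frac{\int_X\bigl(6|du|^2+su^2\bigr)}{\|u\|_{L^4}^2} $$
be the Yamabe constant. It is positive if $s>0$. We write $\chi(X)=2+b^++b^-$ for the Euler characteristic.

The next lemma is a version for $\SO(3)$-connections of the estimate in \cite{GL} for line bundles. A refined Kato inequality is used in a similar way in \cite{GKS}, where it is applied to the curvature instead of a spinor.

\begin{lemma}\label{lem:yamabe}
Assume $Y(g)>0$, and let $A$ be a connection on $V=V_{w_X,p}$ with $p>\sigma$. Then
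$$ Y(g)^2\leq96\pi^2\,e^+(A)\,. $$
If equality holds, then $p=2\chi(X)+3\sigma$.
\end{lemma}

\begin{proof}
We again argue in three steps.

\textsc{Step 1.} We find a harmonic spinor. Choose a spin$^c$ structure with spinor bundles $W^\pm$ and determinant line bundle $L$. As $c_1(L)$ is a lift of $w_2(V)$, there is a Hermitian bundle $E$ of rank $2$ with $\det E=L^{-1}$ and $\mathfrak{su}(E)=V$. We have $p=c_1(E)^2-4c_2(E)$. A connection on $L$, its dual on $\det E$, the Levi-Civita connection and $A$ determine a connection $\nabla$ on $W^\pm\otimes E$ and a Dirac operator $\Dirac$ from sections of $W^+\otimes E$ to sections of $W^-\otimes E$. By the index theorem,
$$ \ind\Dirac=\int_X\widehat A(X)\,e^{c_1(L)/2}\ch(E)=\frac{p-\sigma}4>0\,. $$

The curvatures of $L$ and $\det E$ cancel in the Lichnerowicz formula \cite[Chapter II, \S8]{LM}, which becomes
$$ \Dirac^*\Dirac=\nabla^*\nabla+\frac s4+\cF\,. $$
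To describe $\cF$, write $F_A^+=\sum_i\omega_i\otimes v_i$ at a given point, with $\omega_i$ as in the proof of Lemma~\ref{lem:graft}. Then $\cF$ is the sum over $i$ of the tensor products of the Clifford action of $\omega_i$ on $W^+$, which has norm $2$, with the action of $v_i\in\mathfrak{su}(E)$ on $E$, which has norm $|v_i|/2$. Since $|F_A^+|^2=2\sum_i|v_i|^2$, the operator norm of $\cF$ is at most
$$ \sum_i|v_i|\leq\sqrt{3/2}\;|F_A^+|\eqqcolon K\,. $$

The bundle $W^+\otimes E$ and its connection have structure group
$$ \bigl(\SU(2)\times\SU(2)\bigr)/\{\pm1\}\,, $$
acting on $\CC^2\otimes\CC^2\cong\HH\otimes_\RR\CC$ by $(q_1,q_2)\cdot q=q_1qq_2^{-1}$. So $W^+\otimes E$ is the complexification of a real bundle of rank $4$. In this description $\cF$ is a sum of products of left and right multiplications by quaternions. Hence $\Dirac^*\Dirac$ commutes with complex conjugation, and there is a \emph{real} section $\psi\neq0$ with $\Dirac\psi=0$.

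\textsc{Step 2.} We prove the inequality. Put $h\coloneqq|\psi|^2$ and $\Delta\coloneqq d^*d$. The Lichnerowicz formula gives
$$ \tfrac12\Delta h=\langle\nabla^*\nabla\psi,\psi\rangle-|\nabla\psi|^2\leq\Bigl(K-\frac s4\Bigr)h-|\nabla\psi|^2\,. $$
The refined Kato inequality for harmonic spinors in dimension four says that $|d|\psi||^2\leq\frac34|\nabla\psi|^2$ wherever $\psi\neq0$; see \cite{CGH,Feehan}. Hence $|dh|^2\leq3h|\nabla\psi|^2$ everywhere. For $\eps>0$, the smooth function $u_\eps\coloneqq(h+\eps)^{1/3}$ therefore satisfies
\begin{align*}
6\Delta u_\eps&=2(h+\eps)^{-2/3}\Delta h+\tfrac43(h+\eps)^{-5/3}|dh|^2\\
&\leq(4K-s)\,h\,(h+\eps)^{-2/3}\,.
\end{align*}
We multiply by $u_\eps$ and integrate to get
$$ 6\int_X|du_\eps|^2\leq\int_X(4K-s)\,h\,(h+\eps)^{-1/3}\,. $$
As $\eps\to0$, the functions $u_\eps$ stay bounded in $W^{1,2}$ and converge uniformly to $u\coloneqq h^{1/3}$. So $u\in W^{1,2}(X)$, and
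\begin{equation}\label{eq:yamabe-chain}
Y(g)\|u\|_{L^4}^2\leq\int_X\bigl(6|du|^2+su^2\bigr)\leq4\int_XKu^2\leq4\|K\|_{L^2}\|u\|_{L^4}^2\,.
\end{equation}
The claimed inequality follows, because $16\|K\|_{L^2}^2=24\|F_A^+\|_{L^2}^2=96\pi^2e^+(A)$.

\textsc{Step 3.} Suppose that equality holds. By \eqref{eq:yamabe-chain}, the continuous function $u\geq0$ attains the infimum which defines $Y(g)$. It is thus a weak solution of $6\Delta u+su=cu^3$ for a constant $c$. By elliptic regularity $u$ is of class $C^2$, and by the strong maximum principle $u>0$. So the real section $\psi$ has no zeros, and $\psi/|\psi|$ reduces the structure group to the stabilizer of $1\in\HH$. This stabilizer is the diagonal $\SO(3)$. Hence the $\SO(3)$-bundles associated with the two factors $\SU(2)$ are isomorphic. They are $\Lambda^+T^*X$ and $V$, so $p=p_1(\Lambda^+T^*X)=2\chi(X)+3\sigma$.
\end{proof}

\begin{proposition}\label{prop:yamabe}
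Let $X$ be non-spin and $Y(g)>0$. The pair $(w_X,\sigma+4)$ is good in each of the following cases:
\begin{enumerate}
\item $\sigma\leq-4$;
\item $-3\leq\sigma\leq0$, $b^+>0$ and $Y(g)^2\geq96\pi^2(\sigma+4)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $p=\sigma+4$. By Lemma~\ref{lem:odd} and Theorem~\ref{thm:existence}(3), we only have to show that $(w_X,p)$ lies in the gap. As $w_X\neq0$, we can use Remark~\ref{rem:gap}.

In the first case we have $p\leq0$. By Lemma~\ref{lem:yamabe}, every connection on $V_{w_X,p'}$ with $p'\geq p$ has $e^+>0$, so it is not anti-self-dual.

In the second case we have $1\leq p\leq4$, so we only need to exclude a self-dual connection $A$ on $V_{w_X,p}$ itself. Such a connection has $e^+(A)=p$. Our assumption on $Y(g)$ then forces equality in Lemma~\ref{lem:yamabe}. Thus
$$ \sigma+4=2\chi(X)+3\sigma=\sigma+4+4b^+\,, $$
which contradicts $b^+>0$.
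\end{proof}

\begin{corollary}\label{cor:psc}
If $|\sigma|\geq4$, then every metric of positive scalar curvature on $X$ has a good pair.
\end{corollary}

\begin{proof}
A spin four-manifold of positive scalar curvature has signature zero by the theorem of Lichnerowicz \cite[Chapter II, \S8]{LM}, so $X$ is not spin. We orient $X$ such that $\sigma\leq-4$ and apply Proposition~\ref{prop:yamabe}(1).
\end{proof}

\begin{corollary}\label{cor:delPezzo}
Let $X$ be a blowup of $\CC\PP^2$ in $n$ points, where $3\leq n\leq8$, and let $g$ be a K\"ahler--Einstein metric on $X$. Then $(w_X,5-n)$ is good for $g$.
\end{corollary}

\begin{proof}
The surface $X$ is non-spin, with $b^+=1$, $\sigma=1-n$ and $c_1(X)^2=9-n$. As $X$ is rational, the constant $s$ is positive. An Einstein metric attains the Yamabe constant of its conformal class, by Obata's theorem and the solution of the Yamabe problem \cite{Obata,LP}. The Ricci form is $s/4$ times the K\"ahler form, so
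$$ Y(g)^2=s^2\Vol(X)=32\pi^2c_1(X)^2=32\pi^2(9-n)\,. $$
For $n\geq5$ we apply Proposition~\ref{prop:yamabe}(1). For $n\in\{3,4\}$ we have $9-n\geq3(5-n)$, and we apply Proposition~\ref{prop:yamabe}(2).
\end{proof}

\begin{remark}
For $n=3$ the last inequality is an equality. This is why we needed the equality case of Lemma~\ref{lem:yamabe}.
\end{remark}

\subsection{Generic metrics}

We use the generic metrics theorem in the following form.

\begin{theorem}[{\cite[Chapter 3]{FU}, \cite[Section 4.3]{DK}}]\label{thm:FU}
Assume $b^+>0$. For a $C^\infty$-dense set of metrics on $X$, no bundle $V_{w,p}$ with $w\neq0$ and $-2p<3(1+b^+)$ carries an anti-self-dual connection.
\end{theorem}

Here irreducible solutions are excluded since their moduli space is generically a manifold of dimension $-2p-3(1+b^+)$, and reducible ones are excluded since $b^+>0$. The references work with metrics of class $C^k$ for large $k$. By Uhlenbeck compactness the conclusion is an open condition on such metrics, so it also holds for a dense set of smooth ones.

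\begin{theorem}\label{thm:generic}
If $b^+\geq2$ or $b^-\geq2$, then the set of metrics which have a good pair $(w,p)$ with $|p|\leq7$ is $C^0$-open and $C^\infty$-dense.
\end{theorem}

\begin{proof}
The set is open by Lemma~\ref{lem:good}. We orient $X$ such that $b^+\geq b^-$, which gives $b^+\geq2$. It suffices to show that the set contains every metric $g$ as in Theorem~\ref{thm:FU}.

If $X$ is spin, let $(w,p)$ be the pair of Theorem~\ref{thm:spin}. We have $-2p\leq8<3(1+b^+)$. So $V_{w,p}$ carries no anti-self-dual connection, and $(w,p)$ is good.

If $X$ is not spin, let $p$ be the integer with $-7\leq p\leq0$ and $p\equiv\sigma+4\pmod8$. If $b^+\geq4$, then $-2p\leq14<3(1+b^+)$. If $b^+\in\{2,3\}$, then $0\leq\sigma\leq3$, so $p=\sigma-4$ and $-2p\leq8<3(1+b^+)$. In both cases there is no anti-self-dual connection on $V_{w_X,p'}$ for $p'\geq p$. Hence $(w_X,p)$ lies in the gap by Remark~\ref{rem:gap}, and it is good by Theorem~\ref{thm:existence}(3) and Lemma~\ref{lem:odd}.
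\end{proof}

In view of Lemma~\ref{lem:good}, Theorem~\ref{thm:main-general} now follows from Theorem~\ref{thm:generic}, Corollary~\ref{cor:psc} and Corollary~\ref{cor:every}.

\subsection{K\"ahler--Einstein surfaces}\label{subsec:KE}

\begin{proof}[Proof of Theorem~\ref{thm:main-KE}]
Parts (i) and (ii) follow from Proposition~\ref{prop:K3} and Corollary~\ref{cor:delPezzo}, together with Lemma~\ref{lem:good}. If $(X,g)$ is homogeneous, then it admits no mixed minimizer by Theorem~\ref{thm:stern}.

Assume that $(X,g)$ is not homogeneous. If $s=0$, then the canonical bundle is flat, hence trivial. So $X$ is a K3 surface and (i) applies.

If $s>0$, then $X$ is a del Pezzo surface. So it is $\CC\PP^2$, $\CC\PP^1\times\CC\PP^1$, or a blowup of $\CC\PP^2$ in $n$ points with $1\leq n\leq8$. A K\"ahler--Einstein metric on a Fano manifold is unique up to scaling and automorphisms \cite{BM}. On the first two surfaces $g$ would therefore be the standard metric, which is homogeneous. For $n=1$ and $n=2$ the automorphism group is not reductive, so there is no K\"ahler--Einstein metric \cite{Matsushima}. Hence $3\leq n\leq8$ and (ii) applies.
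\end{proof}

\end{document}
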